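# Regularity without the uni-constant assumption: anisotropic energies in the critical dimension, and counterexamples above it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider integrals $\int F(x,u,Du)$ for maps from an $n$-dimensional domain to a closed manifold, with $F$ strongly convex and homogeneous of degree $n$ in the gradient. For $2\le n\le 8$ we prove that every $W^{1,n}$ critical point is Hölder continuous. We assume no isotropy, no conformal invariance and no symmetry of the target. The theorem covers Cosserat shells with general quadratic curvature energy and Cosserat solids with general cubic curvature energy. Above the critical dimension, the uni-constant assumption cannot be dropped in general. For the three-dimensional Oseen–Frank equations we show that smallness in the natural Morrey norm implies continuity if and only if the three Frank constants coincide.

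## 1 Introduction

### 1.1 Regularity background and the problem

We study weak critical points of
$$E(u)=\int_\omega F(x,u,Du)\,dx,\qquad u:\omega\subset\mathbb R^n\to\mathcal N,\tag{1.1}$$
where $\mathcal N$ is a closed manifold and $F(x,y,\xi)$ is convex and homogeneous in $\xi$. In coordinates they solve
$$\operatorname{Div}F_\xi(x,u,Du)=F_y(x,u,Du).\tag{1.2}$$
If the degree of homogeneity is $n$, the problem is critical. Maps of finite energy just fail to be continuous, and the right-hand side is merely integrable. Growth conditions alone do not give continuity, by an example of Frehse [8].

For $n=2$, Hélein [13] proved that weakly harmonic maps are smooth. Rivière [18] treated all conformally invariant elliptic Lagrangians by writing (1.2) with an antisymmetric potential. In higher dimensions, weakly harmonic maps can be nowhere continuous [17], but they are smooth when their gradient has small Morrey norm (Evans [7], Bethuel [2], Rivière–Struwe [19]).

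For $F=|\xi|^n$ and $n\ge3$, continuity was proved for homogeneous targets [23] and under additional assumptions on the solution. The general case is recorded as open in [20, 16, 21]. Martino–Schikorra [16] and Schlagenhauf [21] showed that antisymmetry does not suffice there. For anisotropic $F$, the system has no evident antisymmetric structure to begin with. Di Fratta [6] treats certain anisotropic planar systems, assuming a bound on the divergence of the potential.

We prove two results.

* For $2\le n\le8$, **dilation invariance and convexity alone imply Hölder continuity** (Theorem 5.1). Our main concern is $n\ge3$ without rotation invariance. Weakly $n$-harmonic maps in these dimensions are a special case.
* In three dimensions, **the small Morrey norm theorem fails for every Oseen–Frank energy other than the uni-constant one** (Theorem 6.1).

Both rest on one mechanism. On a long annulus around a concentration of energy, called a neck, a solution resembles $v\log|x|+\varphi(x/|x|)$. Its mean value and its flux $p$ follow a Hamiltonian flow in $\log|x|$, and the Hamiltonian is a power of a norm of $p$. This norm is conserved along necks. Where a concentration splits, the sum of the norms can only grow. On the finest scales no flux remains, because the right-hand side of (1.2) is integrable. So there can be no flux at all.

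The difficulty is that weak solutions are not known to satisfy a Pohozaev identity. A neck of amplitude $\varepsilon$ may also extend over $\varepsilon^{-n}$ scales and contain infinitely many smaller concentrations. We obtain an approximate Pohozaev identity for a truncated map. Its error is controlled by the very flux bound that we are improving.

Above the critical dimension, necks surround lines, and each direction has its own Hamiltonian. By changing direction repeatedly, one can make the flux disappear.

We use Lipschitz truncation in the manner of Acerbi–Fusco [1] and Lewis [14]. The induction separating point-like from spread-out mass was suggested by Stolyarov's work on Maz'ya's inequalities [22]. That necks follow geodesics is familiar for harmonic maps [3]. The arrays of lines in Section 6 are modelled on Mikado flows [5].

### 1.2 Mechanical background and application

In a Cosserat continuum, each point carries a rotation $R\in SO(3)$ whose derivatives enter a curvature energy. Even for isotropic materials this energy has three constants. Gastel and Neff [10] proved smoothness for the flat membrane shell with the uni-constant energy $|DR|^2$, and asked whether that restriction can be removed. The results for solids [9, 15] also concern powers of $|DR|$. Corollary 5.2 removes the restriction whenever the growth exponent equals the dimension. For nematic liquid crystals, minimizers are partially regular for all positive Frank constants [12]. Theorem 6.1 shows that weak solutions are far more sensitive to these constants.

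Sections 2 and 3 fix notation and models. Section 4 introduces the system and the flux norm. Sections 5 and 6 prove the two theorems.

## 2 Notation

We put $n'=n/(n-1)$ and $S=\mathbb S^{n-1}$. For a ball $B$, we write $\lambda B$ for the concentric dilate and $u_B$ for the mean of $u$. The uncentred maximal operator is $\mathcal M$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ depends only on the structural data.

A *Whitney covering* of an open set $O\ne\mathbb R^n$ consists of balls $B_i=B_{r_i}(x_i)$ with $r_i=\operatorname{dist}(x_i,O^c)/20$, such that the balls $10B_i$ have bounded overlap. It comes with a partition of unity $\chi_i\ge0$ on $O$, with $\chi_i$ supported in $B_i$ and $|D\chi_i|\lesssim1/r_i$.

## 3 The mechanical models

### 3.1 Cosserat shells and solids

Let $\Gamma=(\operatorname{axl}(R^T\partial_jR))_j$ be the wryness tensor. For a shell with midsurface $m:\omega\subset\mathbb R^2\to\mathbb R^3$ we consider
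$$\int_\omega W(x,R^TDm,\Gamma)\,dx.\tag{3.1}$$
Here $W$ is a polynomial of degree two in its last two arguments, with smooth coefficients and positive definite quadratic part. This includes the membrane $\Gamma$-limit in [10] for all positive moduli and curvature constants. It also allows the $x$-dependence of curved shells.

For a solid with deformation $\varphi:\mathcal U\subset\mathbb R^3\to\mathbb R^3$ we consider
$$\int_{\mathcal U}Q_1(R^TD\varphi-\mathbb 1)+Q_2(\Gamma)^{3/2}\,dx,\tag{3.2}$$
with arbitrary positive definite quadratic forms $Q_1,Q_2$.

### 3.2 The Oseen–Frank energy

For $u:\mathcal U\to\mathbb S^2$ and $K_1,K_2,K_3>0$, this energy is
$$\tfrac12\int_{\mathcal U}K_1(\operatorname{div}u)^2+K_2(u\cdot\operatorname{curl}u)^2+K_3|u\times\operatorname{curl}u|^2\,dx.\tag{3.3}$$
As in [12], we add the null Lagrangian $\frac12\min_iK_i\,(\operatorname{tr}((Du)^2)-(\operatorname{div}u)^2)$. This leaves the equations unchanged and makes the integrand positive definite.

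## 4 The Euler–Lagrange equations

### 4.1 Removing the constraint

Let $F:\omega\times\mathbb R^k\times\mathbb R^{k\times n}\to\mathbb R$ be positively $n$-homogeneous in $\xi$ and locally $C^{1,1}$ in $(y,\xi)$. For some $C_0$ and $\alpha\in(0,1]$, assume
$$C_0^{-1}|\xi|^{n-2}\le F_{\xi\xi}\le C_0|\xi|^{n-2},\qquad|F_{y\xi}|\le C_0|\xi|^{n-1},\qquad|F_{yy}|\le C_0|\xi|^n,\tag{4.1}$$
$$|\xi|\,|F_\xi(x,y,\xi)-F_\xi(x',y,\xi)|+|F_y(x,y,\xi)-F_y(x',y,\xi)|\le C_0|x-x'|^\alpha|\xi|^n.\tag{4.2}$$
The system we treat is the distributional equation
$$\operatorname{Div}a=b,\qquad\begin{aligned}|a-F_\xi(x,u,Du)|&\le C_0(1+|Du|)^{n-1-\alpha},\\|b-F_y(x,u,Du)|&\le C_0(1+|Du|)^{n-\alpha}+f,\end{aligned}\tag{4.3}$$
where $a,b$ are measurable and $0\le f\in L^q_{\rm loc}$ with $q>1$.

Suppressing $x$, (4.1) and homogeneity give $F\approx|\xi|^n$, $|F_y|\lesssim|\xi|^n$, and
$$\begin{gathered}(F_\xi(y,\xi+\xi')-F_\xi(y,\xi))\cdot\xi'\gtrsim|\xi'|^n,\\F(y+z,\xi+\xi')\ge F+F_\xi\cdot\xi'+F_y\cdot z+c\big(|\xi|^{n-2}|\xi'|^2+|\xi'|^n\big)-C|\xi|^n|z|^2.\end{gathered}\tag{4.4}$$

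Now let $\mathcal N\subset\mathbb R^k$ be a smooth closed manifold. We also allow its product with a Euclidean space, if the integrand is invariant under translations of that factor. An integrand on $\operatorname{Hom}(\mathbb R^n,T\mathcal N)$ is *elliptic of degree $n$* if it is positively $n$-homogeneous, and smooth with $F_{\xi\xi}>0$ for $\xi\ne0$. Let $\Pi$ be the nearest point projection. A map $u\in W^{1,n}(\omega,\mathcal N)$ is a *weak critical point* if $\frac d{dh}\big|_{0}E(\Pi(u+h\Phi))=0$ for all $\Phi\in C_c^\infty(\omega,\mathbb R^k)$.

**Lemma 4.1.** *A weak critical point of an elliptic integrand of degree $n$ locally solves a system of the form (4.1)–(4.3).*

**Proof.** By homogeneity, $G=F^{2/n}$ also has positive definite Hessian for $\xi\neq0$. Put $Z(y)=y-\Pi(y)$ and, near $\mathcal N$,
$$\tilde G(x,y,\xi)=G(x,\Pi(y),d\Pi(y)\xi)+|dZ(y)\xi|^2.$$
Since $d\Pi+dZ$ is the identity, $\tilde G$ is uniformly convex in $\xi$. Interpolate it with $|\xi|^2$ away from $\mathcal N$, using a cutoff in $y$. Then $\tilde F=\tilde G^{n/2}$ satisfies (4.1) and (4.2).

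We have $|D(Z(u+h\Phi))|\le C_\Phi|h|(1+|Du|)$. Hence the $\tilde F$-energy of $u+h\Phi$ equals $E(\Pi(u+h\Phi))+O(h^2)$. So $u$ solves (1.2) for $\tilde F$. ∎

Lower order terms and forces are absorbed in the errors of (4.3).

### 4.2 Logarithmic solutions and the flux norm

Freeze $x=x_0$ in $F$ and use the coordinates $x=x_0+\exp(t)\theta$ on the cylinder $\mathbb R\times S$. We write
$$\nabla w=|x-x_0|Dw=\partial_tw\otimes\theta+\nabla_\theta w,$$
so that $F(w,Dw)\,dx=F(w,\nabla w)\,dt\,d\theta$. For $y,p\in\mathbb R^k$ define
$$H(y,p)=\max_{v\in\mathbb R^k,\ \varphi\in W^{1,n}(S,\mathbb R^k)}\Big\{p\cdot v-\int_SF(y,v\otimes\theta+\nabla_\theta\varphi)\Big\},\qquad\|p\|_y=H(y,p)^{1/n'}.\tag{4.5}$$
The function $H(y,\cdot)$ is convex and positively $n'$-homogeneous. Hence $\|\cdot\|_y$ is subadditive and positively homogeneous, though not necessarily even. Since $|F_y|\lesssim F$,
$$\|p\|_y\approx|p|,\qquad\|p\|_{y'}\le\exp(C|y-y'|)\|p\|_y.\tag{4.6}$$

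Let $(v,\varphi)$ be the maximizer with $\int_S\varphi=0$. Put $U=vt+\varphi(\theta)$ and $\Xi=\nabla U$. Then $\|\Xi\|_{L^n(S)}\approx|p|^{1/(n-1)}$. As $n>\dim S$, the function $\varphi$ is continuous and $|v|+\sup|\varphi|\lesssim|p|^{1/(n-1)}$. The first variation in (4.5) gives
$$\int_SF_\xi(y,\Xi)\theta=p,\qquad\int_{\mathbb R\times S}F_\xi(y,\Xi)\cdot\nabla\Phi=0\tag{4.7}$$
for every compactly supported $\Phi\in W^{1,n}$.

## 5 Regularity

**Theorem 5.1 (interior regularity).** *Let $2\le n\le8$. Every solution $u\in W^{1,n}_{\rm loc}(\omega,\mathbb R^k)$ of (4.1)–(4.3) lies in $W^{1,n+\delta}_{\rm loc}$ for some $\delta>0$, and is therefore locally Hölder continuous. In particular this holds for all weak critical points of elliptic integrands of degree $n$, with any closed target.*

**Corollary 5.2.** *Weak critical points $(m,R)\in W^{1,2}$ of (3.1) are smooth in the interior. For weak critical points $(\varphi,R)\in W^{1,2}\times W^{1,3}$ of (3.2), both $R$ and $D\varphi$ are locally Hölder continuous.*

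### 5.1 Flux bounds control the gradient

Fix a ball $B^*\Subset\omega$ of radius at most $1$. Decrease $\alpha$ so that $q(n-\alpha)>n$, and put
$$\kappa=1+\mathcal M(f^q1_{B^*})^{\frac1{q(n-\alpha)}},\qquad g=(|Du|+\kappa)1_{B^*},\qquad M=(\mathcal Mg^{n-1})^{\frac1{n-1}}.$$
Powers less than one of a maximal function are $A_1$ weights [4], so $(\kappa^n)_B\lesssim\inf_B\kappa^n$ on every ball. In particular $M\in L^n$. For a ball $B$ of radius $r$, let
$$\nu=M^n\,dx,\qquad E_\lambda=\{M>\lambda\},\qquad e(B)=r\sup_{B'\supset B}\big((g^{n-1})_{B'}\big)^{\frac1{n-1}}.$$
On $B^*$ we have
$$|a|\lesssim g^{n-1},\qquad|b|\lesssim M^n,\qquad a\cdot Du\ge cg^n-C\kappa^n.\tag{5.1}$$
Moreover $e(B)\le r\inf_BM$, and so $e(B)^n\lesssim\nu(B)$. For $B\subset B^*$, the mean oscillation of $u$ on $B$ is $\lesssim e(B)$. If $40B\not\subset E_\lambda$, then
$$e(B)\lesssim\lambda r,\qquad\int_B(\lambda g^{n-1}+\kappa^n)\lesssim\lambda^n|B|.\tag{5.2}$$
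Finally, the precise representative of $u$ is $C\lambda$-Lipschitz on $B^*\setminus E_\lambda$ [1, 14]. Let $u_\lambda$ be a $C\lambda$-Lipschitz extension of this restriction.

The *flux* of a compactly supported Lipschitz function $\phi$ is
$$p(\phi)=\int\phi\,b=-\int a\,D\phi.$$
Call $B$ *admissible* if $4B\subset B^*$. For $0<A\le A_0$ and $1\le\gamma\le2$, let $P(A,\gamma,s_0)$ be the following statement. For every admissible $B$ with $s:=\nu(2B)\le s_0$,
$$|p(\phi)|\le As^\gamma+Ke(B)^n\quad\text{whenever }\phi=0\text{ off }B\text{ and }|D\phi|\le1/r.\tag{5.3}$$
By (5.1), we can fix $A_0$ so that $P(A_0,1,s_0)$ always holds. We write
$$\varepsilon(B)=(As^\gamma)^{1/(n-1)}.$$

The constant $K$ is chosen in Section 5.4. **Implicit constants never depend on $A$, $\gamma$ or $K$.** We always take $s_0$ small, depending on $K$ and $\gamma$ but not on $A$. Then $e(B)$ and $\varepsilon(B)$ are as small as we wish.

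**Lemma 5.3.** *There is a structural $\delta\in(0,1)$ with the following property. Assume $P(A,\gamma,s_0)$. Let $B$ be admissible with $s\le s_0$, and write $e=e(B)$, $\varepsilon=\varepsilon(B)$. Then for all $\lambda>0$,*
$$\lambda^n|E_\lambda\cap\tfrac32B|\lesssim\Big(\frac e{\lambda r}\Big)^\delta e^n+\varepsilon^n.\tag{5.4}$$
*Consequently, for balls $B'\subset\frac32B$ of radius $r'$,*
$$e(B')\lesssim(r'/r)^{\delta/2n}e+\varepsilon,\qquad\nu(\tfrac32B\setminus E_\lambda)\lesssim e^n+\varepsilon^n\log(2+\lambda r/\varepsilon).\tag{5.5}$$

**Proof.** Put $X(\lambda,\varrho)=\lambda^n|E_\lambda\cap B_\varrho|$, with $B_\varrho$ concentric to $B$. The weak type inequality gives $|E_\lambda\cap3B|\lesssim(e/\lambda r)^{n-1}r^n$. So a ball in $E_\lambda$ that meets $2B$ has radius at most $h=Cr(e/\lambda r)^{1/2}$, provided $h\le r/4$.

Let $T$ be large, $2\lambda\le\lambda'\le T^3\lambda$, and $\frac32r\le\varrho<\varrho'\le2r$ with $\varrho'-\varrho\ge100T^3h$. Choose a cutoff $\zeta$ equal to $1$ on $B_{\varrho+2h}$ and supported in $B_{\varrho'-40h}$, with $|D\zeta|\le1/(T^3h)$. We test (4.3) with $\Phi=\zeta(u_{\lambda'}-u_\lambda)$.

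On a Whitney ball $B_i$ of $E_\lambda$ meeting $\operatorname{supp}\zeta$, we have $|u_{\lambda'}-u_\lambda|\lesssim\lambda'r_i$. Thus $\Phi=0$ off $E_\lambda$, $D\Phi=\zeta Du+O(\lambda)$ on $E_\lambda\setminus E_{\lambda'}$, and $|D\Phi|\lesssim\lambda'$ everywhere. By (5.1) and (5.2),
$$\int_{E_\lambda\setminus E_{\lambda'}}\zeta g^n\lesssim X(\lambda,\varrho')+X(\lambda',\varrho')+\Big|\int b\cdot\Phi\Big|.$$
Apply (5.3) to the components of $\chi_i\Phi$. Since $\lambda r_i\lesssim s_0^{1/n}$ and $\sum\varepsilon(B_i)^n\lesssim\varepsilon^n$, Young's inequality gives, for small $s_0$,
$$\Big|\int b\cdot\Phi\Big|\lesssim T^3\sum\lambda r_i\big(\varepsilon(B_i)^{n-1}+K(\lambda r_i)^n\big)\lesssim X(\lambda,\varrho')+C_T\varepsilon^n.$$

Vitali's lemma yields $|E_\sigma\cap B_\varrho|\lesssim\sigma^{1-n}\int_{\{g>\sigma/2\}}\zeta g^{n-1}$. Integrating in $\sigma$, and using (5.2) on $E_{\lambda'}$, we obtain
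$$\int_{2\lambda}^{\lambda'}X(\sigma,\varrho)\frac{d\sigma}\sigma\lesssim\int_{E_\lambda}\zeta g^{n-1}\min(g,\lambda')\lesssim X(\lambda,\varrho')+X(\lambda',\varrho')+C_T\varepsilon^n.\tag{5.6}$$
The implicit constants do not depend on $T$.

Let $\lambda_j=T^je/r$ and $Y_j(\varrho)=\int_{\lambda_j}^{\lambda_{j+1}}X(\sigma,\varrho)\,d\sigma/\sigma$. Average (5.6) logarithmically over $\lambda\in[\lambda_{j-1},\lambda_j/2]$ and $\lambda'\in[\lambda_{j+1},\lambda_{j+2}]$. Fixing $T$ large, we find
$$Y_j(\varrho)\le\tfrac1{100}\big(Y_{j-1}(\varrho')+Y_{j+1}(\varrho')\big)+C_1\varepsilon^n\quad\text{if }j\ge1,\ \varrho'-\varrho\ge C_1rT^{-j/2}.$$
We also have $Y_j\le s$ and $Y_j\lesssim T^je^n$. For $J\in\mathbb N$, consider the finite number
$$Z=\sup_{j\ge0,\ 3r/2\le\varrho<2r}(2-\varrho/r)^4\,2^{\min(j,J)}\big(Y_j(\varrho)-2C_1\varepsilon^n\big)_+.$$
If the recursion applies with $\varrho'=\varrho+(2r-\varrho)/4$, the corresponding term is at most $Z/2$. Otherwise it is $\lesssim T^{-2j}2^jT^je^n\le e^n$. Hence $Z\lesssim e^n$, uniformly in $J$. This gives $Y_j(3r/2)\lesssim2^{-j}e^n+\varepsilon^n$, and (5.4) follows. For $\lambda\le2e/r$ it is trivial.

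For (5.5), first take $\lambda=e(B')/2r'$, so that $B'\subset E_\lambda$. For the second inequality, integrate (5.4) over the levels between $(e+\varepsilon)/r$ and $\lambda$. ∎

### 5.2 Decomposing a ball

Put $\beta=10^{-3}$ and $\beta_1=\beta/2n^2$. The core of the proof is the following self-improvement.

**Proposition 5.4.** *Let $n\le8$. There are $K$ and thresholds $s_*(\gamma)>0$ such that $P(A,\gamma,s_0)$ implies $P(A/2,\gamma,s_0)$, provided $s_0\le s_*(\gamma)$ and either $\gamma=2$ or $s_0^{\beta_1}\le A$.*

We assume its hypotheses until the end of Section 5.4. Fix $B,r,s,e,\varepsilon$ as in Lemma 5.3 and set
$$\Lambda=\varepsilon^{-10n/\delta},\qquad L=\varepsilon^{-1+4n\beta},\qquad L_*=\varepsilon^{-1+3\beta}.$$
We write $X\preceq Y$ for $X\le C|\log\varepsilon|^CY$, and use $\tilde O$ accordingly. Since $s\gtrsim\varepsilon^{n-1}$, the hypothesis on $A$ gives
$$s\lesssim\varepsilon^{(n-1)/\gamma-\beta/2n}\quad\text{if }\gamma<2.\tag{5.7}$$

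Let $\rho\in(0,2r]$ be the least radius for which some $x_0\in\overline B$ satisfies
$$\nu(B_\rho(x_0)\cap2B)\ge(1-\varepsilon^\beta)s.$$
Define $\ell(x)=\max(|x-x_0|,\rho)$ and the open set $O=\{M\ell>\Lambda\}$. From now on, $B_i$ denotes those Whitney balls of $O$ that meet $\frac54B$. We put $q_i=p(\chi_i)$ and $\|q_i\|=\|q_i\|_{u_{B_i}}$.

Cover $\frac54B$ by *patches* $B'=B_{r'}(x)$, with $x\in\frac54B$ and $r'=\ell(x)/100$, whose doubles have bounded overlap. There are boundedly many patches for each unit interval of $\log\ell$. Apply (5.4) to a patch. It shows that the $B_i$ meeting $B'$ have $r_i\lesssim\varepsilon r'/\Lambda$. Together with (5.2), it gives
$$\sum_{B_i\cap B'\ne\emptyset}e(B_i)^n\lesssim(\Lambda/r')^n|O\cap\tfrac32B'|\lesssim\varepsilon(B')^n+\varepsilon^{10n}\nu(B').\tag{5.8}$$
Summing, and using (5.3), we get
$$\sum e(B_i)^n\lesssim\varepsilon^n,\qquad\sum|q_i|\lesssim\varepsilon^{n-1}.\tag{5.9}$$

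Let $B_i$ meet $B'$, and let $x\in B'\setminus O$. Consider balls of radius $2^{-j}r'$ about $x$, or about $x_i$ down to radius $r_i$. By (5.2) and (5.5), their quantities $e(\cdot)$ are $\lesssim\min(2^{-j\delta/2n}e(B')+\varepsilon,\ 2^{-j}\Lambda)$. Telescoping gives
$$|u_{B_i}-u_{B'}|+|u(x)-u_{B'}|\lesssim e(B')+\varepsilon|\log\varepsilon|.\tag{5.10}$$

Now let $0\le\phi\le1$ be supported in $\frac54B$, with $|D\phi|\lesssim1/\ell$. Its oscillation on each $B_i$ is $\lesssim1/\Lambda$, so
$$p(\phi)=\int_{O^c}\phi\,b+\sum\phi(x_i)q_i+O(\varepsilon^{10n}).\tag{5.11}$$
Suppose also that $\ell\ge r\exp(-6L_*)$ on the support of $\phi$. Summing (5.5) over patches bounds the integral in (5.11) by $C(e^n+L_*\varepsilon^n|\log\varepsilon|)$. By (5.5) and (5.10), $|u_{B_i}-u_B|\lesssim e+L_*\varepsilon$ whenever $\phi(x_i)\ne0$. Hence (4.6) and (5.9) yield
$$\|p(\phi)\|_{u_B}\le\sum\phi(x_i)\|q_i\|+C\,\mathrm{Err},\qquad\mathrm{Err}:=e^n+\varepsilon^{n-1+5\beta/2}.\tag{5.12}$$

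### 5.3 The neck

In this subsection $\rho<r\exp(-6L_*)$, and we use cylinder coordinates about $x_0$. Let $\zeta_t$ be the radial function that equals $1$ below height $t$, equals $0$ above $t+1$, and is affine in between. Put
$$y(t)=u_{B_{\exp t}(x_0)},\qquad N(t)=\|p(\zeta_t)\|_{y(t)},\qquad\mathcal J=[\log\rho+L_*,\ \log r-L_*].$$
For $t\in\mathcal J$ with $t\le\log\rho+2L_*$, the support of $\zeta_t$ meets $O(L_*)$ patches. The proof of (5.12) therefore gives
$$N(t)\le\sum\zeta_t(x_i)\|q_i\|+C\,\mathrm{Err}.\tag{5.13}$$
It remains to cross $\mathcal J$.

Over the $3$-neighbourhood of $\mathcal J$, the set $O$ fills only a small part of each unit segment $Z_t=[t,t+1]\times S$. So $u|_{O^c}$ is $C\Lambda$-Lipschitz in the cylinder metric. Let $w$ be a $C\Lambda$-Lipschitz extension. By (5.5), the patches here and the balls $B_{\exp t}(x_0)$ have $e(\cdot)\lesssim\varepsilon$. Using (5.5), (5.8) and (5.10), we get
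$$\int_{Z_t}|\nabla w|^n\preceq\varepsilon^n,\quad\sup_{Z_t}|w-y(t)|\preceq\varepsilon,\quad|\dot y(t)|\lesssim\varepsilon,\quad|p(\zeta_t)|\lesssim\varepsilon^{n-1}.\tag{5.14}$$

A *block* is an interval $I\subset\mathcal J$ of length $L$ or $2L$. Let $I^+$ be its $2$-neighbourhood, and let $\nu_I$ be the $\nu$-measure of the annulus over its $4$-neighbourhood. Set
$$\eta=\eta_I=(\nu_I/s)^\gamma+\varepsilon^{4n},\qquad\vartheta=\vartheta_I=(\eta_I+L\varepsilon)^{1/n}.$$
By the choice of $\rho$, blocks with bounded overlap satisfy $\sum\nu_I\lesssim\varepsilon^\beta s$. In particular $\vartheta\lesssim\varepsilon^{\beta/n}$. With respect to cylinder measure, (5.8), (5.3) and the definition of $O$ give
$$\Lambda^n|O\cap(I^+\times S)|\lesssim\varepsilon^n\eta^{n'},\qquad\sum_{B_i\text{ meets }I^+\times S}|q_i|\lesssim\varepsilon^{n-1}\eta,\qquad\int_{I\times S}|\nabla w|^n\lesssim\nu_I.\tag{5.15}$$
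Off $O$ we have $\ell g\le\Lambda$. With $F$ frozen at $x_0$, (4.2) and (4.3) give there
$$|\ell^{n-1}a-F_\xi(w,\nabla w)|+|\ell^nb-F_y(w,\nabla w)|\lesssim\Lambda^n\exp(-\alpha L_*)\le\varepsilon^{10n}.\tag{5.16}$$

**Lemma 5.5.** *Let $\Phi\in W^{1,n}\cap C^0$ be supported in $I^+\times S$, and put $\|\Phi\|_*=\|\nabla\Phi\|_n+\|\Phi\|_\infty$. Then*
$$\Big|\int F_\xi(w,\nabla w)\cdot\nabla\Phi+F_y(w,\nabla w)\cdot\Phi\Big|\lesssim\varepsilon^{n-1}\eta\|\Phi\|_*.$$
*For $t\in I$ we also have $\int F_\xi(w,\nabla w)\nabla\zeta_t=-p(\zeta_t)+O(\varepsilon^{n-1}\eta)$.*

**Proof.** We may assume that $\Phi$ is smooth. Test (4.3) with the Lipschitz function equal to $\Phi$ off $O$ and to $\sum\chi_i\Phi_{B_i}$ on $O$. Its gradient on $B_i$ is $\lesssim(|D\Phi|)_{4B_i}$. By (5.2), the contribution of $O$ is
$$\lesssim\Lambda^{n-1}\int_O|\nabla\Phi|+\sum|q_i|\,|\Phi_{B_i}|.$$
The integral in the lemma, restricted to $O$, is $\lesssim\int_O\Lambda^{n-1}|\nabla\Phi|+\Lambda^n|\Phi|$. Hölder's inequality and (5.15) bound both expressions, and (5.16) handles the complement. The second claim follows in the same way from $p(\zeta_t)=-\int aD\zeta_t$. ∎

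**Lemma 5.6.** *Let $I=[t-L,t]$ be a block, and let $U,\Xi$ belong to $(y,p)=(y(t),p(\zeta_t))$. Then*
$$\int_{I\times S}|\nabla w-\Xi|^n\preceq L\varepsilon^n\vartheta^n.$$

**Proof.** By (5.14), $w-U$ is within $\tilde O(\varepsilon)$ of constants $c_-$ and $c_+$ on the first and last unit segments of $I$. Throughout $I$ we have $|w-U-c_-|\preceq L\varepsilon$.

Let $\Phi=w-U-c_-$ over $I'=[t-L+1,t-1]$. Use linear cutoffs on the two end segments to join it to $0$ at $t-L$ and to $c_+-c_-$ at $t$. Continue it by $(c_+-c_-)\zeta_t$ above $t$. Then $\|\Phi\|_*\preceq L\varepsilon$. Lemma 5.5 and (4.7) give
$$\int\big(F_\xi(w,\nabla w)-F_\xi(y,\Xi)\big)\cdot\nabla\Phi\preceq L\varepsilon\,(L\varepsilon^n+\varepsilon^{n-1}\eta).$$
The end segments contribute $\tilde O(\varepsilon^n)$. On $Z_t$ the two fluxes agree up to $O(\varepsilon^{n-1}\eta)$, so $Z_t$ contributes $\tilde O(L\varepsilon^n\eta)$. Replacing $F_\xi(w,\nabla w)$ by $F_\xi(y,\nabla w)$ over $I'$ costs $\tilde O(L^2\varepsilon^{n+1})$. Now use (4.4) and $1/L\le L\varepsilon$. ∎

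Tile $\mathcal J$ from the right by blocks of length $L$. Among the blocks contained in the $L_*$-neighbourhood of each end, choose one with $\nu_I\lesssim\varepsilon^\beta sL/L_*$. These two blocks have $\vartheta\lesssim\varepsilon^{2\beta}$. Number the blocks from the upper chosen one to the lower as $I_j=[t_j-L,t_j]$, $0\le j\le J$.

**Lemma 5.7.** *Let $c_0>0$ be a structural constant. There is $\beta'=\beta'(n,\gamma)>0$ such that $N(t_0)\ge c_0\varepsilon^{n-1}$ implies*
$$N(t_0)\le N(t_J)+\sum(\zeta_{t_0}-\zeta_{t_J})(x_i)\|q_i\|+\varepsilon^{n-1+\beta+\beta'}.$$

**Proof for $\gamma=1$.** Suppose $N(t_j)\ge\frac12c_0\varepsilon^{n-1}$. Then Lemma 5.6 and (5.15) give $\nu_{I_j}\gtrsim L\varepsilon^n$.

Let $(y,p)$ and $(y',p')$ be the means and fluxes at $t_j$ and $t_{j+1}$. With $v,\Xi$ belonging to $(y,p)$, put
$$\bar f=\int_SF_y(y,\Xi),\qquad Q=\sum(\zeta_{t_j}-\zeta_{t_{j+1}})(x_i)q_i.$$
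Lemma 5.6, (5.11) and (5.14)–(5.16) imply
$$y'=y-Lv+\tilde O(L\varepsilon\vartheta),\qquad p'+Q=p-L\bar f+\tilde O(L\varepsilon^n\vartheta).$$
Insert the maximizer for $(y,p)$ in the definition of $H(y',p'+Q)$. The two terms $L\bar f\cdot v$ cancel, and we obtain
$$H(y',p'+Q)\ge(p'+Q)\cdot v-\int_SF(y',\Xi)=H(y,p)+\tilde O(L\varepsilon^{n+1}\vartheta).$$
Take roots and use subadditivity. Changing the base point of each $q_i$ from $y'$ to $u_{B_i}$ costs $\tilde O(L\varepsilon^n\eta)$ in total. Thus
$$N(t_j)\le N(t_{j+1})+\sum(\zeta_{t_j}-\zeta_{t_{j+1}})(x_i)\|q_i\|+\tilde O(\varepsilon^{\beta/n}\nu_{I_j}).$$
By (5.7), these errors add up to $\tilde O(\varepsilon^{n-1+\beta+\beta/2n})$. By (5.15), the sums over $i$ add up to $O(\varepsilon^{n-1+\beta})$. So the assumed lower bound on $N(t_j)$ persists by induction, and summation proves the claim.

**Proof for $\gamma>1$.** We use the averaged Pohozaev quantities
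$$H_j=\frac1L\int_{I_j\times S}F_\xi(w,\nabla w)\cdot(\partial_tw\otimes\theta)-F(w,\nabla w).$$
Lemma 5.6 and (4.7) show that
$$H_j=N(t_j)^{n'}+\tilde O(\varepsilon^n\vartheta_{I_j}).\tag{5.17}$$
Let $I=I_j\cup I_{j+1}$ and $\eta=\eta_I$. We claim that
$$|H_j-H_{j+1}|\preceq\varepsilon^n\big(\eta+L^{-1/2}\eta^{n'/2}\big).\tag{5.18}$$

Let $\chi$ be the tent function on $I$ with slopes $\pm1/L$. For $|h|\le1$, define $w_h$ by $w_h(t+h\chi(t),\theta)=w(t,\theta)$. A change of variables gives
$$\int_{I\times S}F(w_h,\nabla w_h)-F(w,\nabla w)=h(H_j-H_{j+1})+\tilde O(h^2\varepsilon^n/L).\tag{5.19}$$

Put $\Phi=w_h-w$. By (5.14), $\|\Phi\|_\infty\preceq\varepsilon$ and $\|\Phi\|_{L^n(Z_t)}\preceq|h|\varepsilon$. The mean oscillation of $\Phi$ on a ball of radius $2^{-l}$ is $\lesssim\min(\|\nabla\Phi\|_n,2^{-l}\Lambda)$. Telescoping gives
$$\|\Phi\|_*\preceq|h|\varepsilon+\|\nabla\Phi\|_n+\varepsilon^{10n}.$$

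Next apply Lemma 5.5 to $|\Phi|^2(w-y(t))$, whose norm $\|\cdot\|_*$ is at most $\|\Phi\|_*$. Using $F_\xi\cdot\xi=nF$, (5.14) and Young's inequality, we find
$$\int|\nabla w|^n|\Phi|^2\preceq\varepsilon^2\int|\nabla w|^{n-2}\big(|\nabla\Phi|^2+|\Phi|^2\big)+\varepsilon^{n-1}\eta\|\Phi\|_*.$$
By Hölder's inequality, $\varepsilon^2\int|\nabla w|^{n-2}|\Phi|^2\preceq h^2L\varepsilon^{n+2}\le h^2\varepsilon^n/L$.

We now bound the left side of (5.19) from below by (4.4) and Lemma 5.5. The positive terms in (4.4) absorb all terms containing $\nabla\Phi$, at the cost $\tilde O(\varepsilon^n\eta^{n'})$. Using both signs of $h$, we obtain
$$|h|\,|H_j-H_{j+1}|\preceq\varepsilon^n\big(h^2/L+|h|\eta+\eta^{n'}\big).$$
The choice $|h|=\min(1,L^{1/2}\eta^{n'/2})$ proves (5.18).

By (5.17), $H_0\gtrsim\varepsilon^n$. Suppose $H_j\ge H_0/2$, and put $\mu_j=\nu_I/s$. Then (5.15) gives $\mu_j\gtrsim L\varepsilon^n/s$. Hence
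$$\eta\lesssim\mu_j^\gamma\lesssim\varepsilon^{\beta(\gamma-1)}\mu_j.$$
If $\gamma n'\ge2$, which includes $\gamma=2$, then $L^{-1/2}\eta^{n'/2}\lesssim L^{-1/2}\mu_j$. Otherwise put $z=(n-1)/\gamma$. By (5.7), $\mu_j\gtrsim\varepsilon^{n-1-z+5n\beta}$, and therefore
$$L^{-1/2}\eta^{n'/2}\lesssim\varepsilon^{\frac12-(1-\frac n{2z})(n-1-z)-5n\beta}\mu_j.$$
**This is where the dimension bound is needed.** For $n\le8$,
$$\Big(1-\frac n{2z}\Big)(n-1-z)\le\frac{3n}2-1-\sqrt{2n(n-1)}<0.42,\tag{5.20}$$
so the exponent of $\varepsilon$ is at least $0.04$.

In either case, $|H_j-H_{j+1}|\preceq\varepsilon^{n+\beta(\gamma-1)}\mu_j$. Since $\sum\mu_j\lesssim\varepsilon^\beta$, the bound $H_j\ge H_0/2$ persists by induction, and $|H_0-H_J|\preceq\varepsilon^{n+\beta\gamma}$. Applying (5.17) to the two chosen end blocks gives $|N(t_0)-N(t_J)|\preceq\varepsilon^{n-1+\beta\gamma}$. ∎

### 5.4 Induction on scales

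**Proof of Proposition 5.4.** Let $c_1>0$ be a small structural constant, and put
$$\psi(s)=c_1As^{\gamma-1}\big(1+1/|\log s|\big).$$
For $B$ as above and Lipschitz $\phi\ge0$ vanishing off $B$, define
$$\Theta(B,\phi)=\|p(\phi)\|_{u_B}-\psi(s)\int\phi\,d\nu-r\operatorname{Lip}(\phi)\big(K_1e^n+\varepsilon^{n-1+2\beta}\big).$$
Let $\phi_i=\inf_{2B_i}\phi$. We claim that, for a structural constant $K_1$,
$$\Theta(B,\phi)\le\sum_{\phi_i>0}\Theta(B_i,\phi_i\chi_i)_+.\tag{5.21}$$
Normalize $r\operatorname{Lip}(\phi)=1$.

*Step 1: splitting the flux.* We show that
$$\|p(\phi)\|_{u_B}\le\sum z_i\phi_i\|q_i\|+X+C\,\mathrm{Err},\qquad0\le z_i\le1,\tag{5.22}$$
where one of the following holds.

(a) $X\lesssim\varepsilon^{\beta+\beta'}\psi(s)\int\phi\,d\nu$.

(b) $X=\frac12\psi(s)\int_{B_\rho(x_0)}\phi\,d\nu$, and $z_i=0$ whenever $B_i$ meets $B_\rho(x_0)$.

Replacing $\phi(x_i)$ by $\phi_i$ costs only $O(1/\Lambda)$. So if $\rho\ge r\exp(-6L_*)$, then (5.12) gives (a) with $X=0$.

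Otherwise apply (5.12) to $\phi(1-\zeta_{t_0})$. On the support of $\zeta_{t_0}$ we have $\phi=\phi(x_0)+O(\exp(-L_*))$. Also $|u_B-y(t_0)|\lesssim e+L_*\varepsilon$. Hence
$$\|p(\phi)\|_{u_B}\le\sum(1-\zeta_{t_0}(x_i))\phi_i\|q_i\|+\phi(x_0)N(t_0)+C\,\mathrm{Err}.$$
By the choice of $\rho$,
$$\phi(x_0)s\le2\int_{B_\rho(x_0)}\phi\,d\nu+\exp(-L_*).$$
If $N(t_0)\le\frac14c_1\varepsilon^{n-1}$, this gives (b). If not, Lemma 5.7 and (5.13) give (a).

*Step 2: the gain.* Let $\phi_i>0$ and $s_i=\nu(2B_i)$. If $2r_i<\rho$, minimality of $\rho$ gives $s_i\le(1-\varepsilon^\beta)s$. If $2r_i\ge\rho$, then $\ell(x_i)\gg r_i$. In that case $2B_i$ misses $B_\rho(x_0)$, and $s_i\le\varepsilon^\beta s$. Since $|\log s|\lesssim|\log\varepsilon|$, both cases give
$$\psi(s_i)\le\big(1-c\,\varepsilon^\beta|\log\varepsilon|^{-2}\big)\psi(s).$$
By (5.9) and bounded overlap,
$$\sum\phi_i\big(K_1e(B_i)^n+\varepsilon(B_i)^{n-1+2\beta}\big)\lesssim K_1\varepsilon^n+\varepsilon^{2\beta}\psi(s)\int\phi\,d\nu.$$
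Now express $\phi_i\|q_i\|$ in (5.22) through $\Theta(B_i,\phi_i\chi_i)$. The gain $c\varepsilon^\beta|\log\varepsilon|^{-2}$ exceeds the losses $C\varepsilon^{2\beta}+C\varepsilon^{\beta+\beta'}$. In case (b), the part of $\int\phi\,d\nu$ over $B_\rho(x_0)$ is not used by the $B_i$, and it pays for $X$. So
$$\|p(\phi)\|_{u_B}\le\sum\Theta(B_i,\phi_i\chi_i)_++\psi(s)\int\phi\,d\nu+C_2\,\mathrm{Err}+CK_1\varepsilon^n.$$
With $K_1=C_2$ and $\varepsilon$ small, this is (5.21).

*Step 3: iteration.* Each new ball is admissible and has at most half the radius of its parent. It lies in $\{M>1/r\}$, where $r$ is the parent's radius. The functions in any generation add up to at most $\phi$. Moreover $\Theta(B,\phi)\le C\int\phi\,d\nu$ for every pair, by (5.1). After $j+1$ applications of (5.21),
$$\Theta(B,\phi)\le C\nu(E_{2^j})\longrightarrow0.$$
Thus $\Theta\le0$. Apply this to the positive and negative parts of a function in (5.3). We get
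$$|p(\phi)|\le C_3\big(c_1As^\gamma+K_1e^n+\varepsilon^{2\beta}As^\gamma\big),$$
where $C_3$ comes from (4.6) alone. Choose $c_1=1/(4C_3)$ and $K=C_3K_1$. ∎

### 5.5 Hölder continuity and higher regularity

**Proof of Theorem 5.1.** Suppose $P(A_0,\gamma,s_0)$ holds with $\gamma<2$ and $s_0$ small. Proposition 5.4 gives $P(2^{-j}A_0,\gamma,2^{-j/\beta_1}s_0)$ for every $j$. This implies $P(A_0,\min(2,\gamma+\beta_1/2),s_0')$ for some $s_0'>0$. Starting from $\gamma=1$, we reach $\gamma=2$ after finitely many steps.

For $\gamma=2$ we can halve $A$ indefinitely without changing $s_0$. Hence (5.4) holds without the term $\varepsilon^n$ on all sufficiently small admissible balls. So $Du\in L^{n+\delta/2}$ near the centre of $B^*$, which was arbitrary. Morrey's embedding and Lemma 4.1 finish the proof. ∎

**Proof of Corollary 5.2.** For (3.1), apply Theorem 5.1 with $\mathcal N=\mathbb R^3\times SO(3)$. In a chart, the equations then have continuous elliptic leading coefficients and a right-hand side bounded by $C(1+|Du|^2)$. Linear $L^q$ theory improves $Du\in L^q$, $2<q<4$, to $Du\in L^{2q/(4-q)}$. Finitely many steps give $u\in C^{1,\alpha}$, and Schauder estimates give smoothness [11].

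For (3.2), $\varphi$ solves a linear uniformly elliptic system with bounded coefficients and data. Gehring's lemma gives $|D\varphi|^2\in L^q_{\rm loc}$ for some $q>1$ [11]. Theorem 5.1 applies to $R$ with $f=C(1+|D\varphi|^2)$. Schauder theory then applies to $\varphi$. ∎

## 6 The Oseen–Frank equations in three dimensions

Let $\mathcal U\subset\mathbb R^3$ be a ball. We write
$$[h]=\sup_{x,\varrho}\frac1\varrho\int_{B_\varrho(x)\cap\mathcal U}|h|.$$
If $K_1=K_2=K_3$, weak critical points of (3.3) are weakly harmonic maps. They are smooth as soon as $[\,|Du|^2]$ lies below a fixed threshold [7, 19].

**Theorem 6.1.** *Suppose $K_1,K_2,K_3>0$ are not all equal. Let $u_0\in C^\infty(\overline{\mathcal U},\mathbb S^2)$ be a critical point of (3.3), for instance a constant. For every $\epsilon>0$ there is a weak critical point $u\in W^{1,2}(\mathcal U,\mathbb S^2)$ with the same trace, such that $[\,|Du-Du_0|^2]<\epsilon$ and $u$ is nowhere continuous. Its essential oscillation on every ball exceeds a positive number depending only on the $K_i$.*

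Let $F$ be the positive definite integrand of Section 3.2. For smooth $u$, the *residual* $\mathcal R(u)=\operatorname{Div}F_\xi-F_y$ is a covector field along $u$. All lengths refer to the round metric.

### 6.1 Shrinking a covector

For a unit vector $\tau$, restrict $F$ to maps that are constant in direction $\tau$. Then (4.5), with $n=2$ on the plane $\tau^\perp$, defines a positive quadratic Hamiltonian $H_\tau$ on $T^*\mathbb S^2$. It satisfies $\partial_pH_\tau=v$ and $\partial_yH_\tau=-\int_SF_y(y,\Xi)$.

For a path $Y(\sigma)$, define its momentum $P$ and the covector $\mathcal G$ by
$$Y_\sigma=\partial_pH_\tau(Y,P),\qquad\mathcal G=P_\sigma+\partial_yH_\tau(Y,P).$$
The geodesics of $H_\tau$ are the paths with $\mathcal G=0$.

**Lemma 6.2.** *There are $\kappa<1$ and $l,C>0$ with the following property. For every covector $p\ne0$ at $y\in\mathbb S^2$, there are $\tau$ and a smooth path $Y:(-\infty,0]\to\mathbb S^2\setminus\{-y\}$, constant near $-\infty$, such that*
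$$(Y,P)(0)=(y,p),\quad\int|\mathcal G|\,d\sigma\le\kappa|p|,\quad\int|Y_\sigma|^2\,d\sigma\le C|p|,\quad|Y(-\infty)-y|=l.$$

**Proof.** Define the acoustic tensor on $T_y\mathbb S^2$ by
$$\mathsf A(\theta)v\cdot v=2F(y,v\otimes\theta)=K_1(v\cdot\theta)^2+K_2(v\cdot y\times\theta)^2+K_3(y\cdot\theta)^2|v|^2.$$
By (4.7), $U$ solves $\operatorname{Div}F_\xi(y,DU)=p\,\delta_0$ in $\tau^\perp$. The Fourier transform of $\Delta U$ is homogeneous of degree zero, and therefore equals $|\xi|^2\mathsf A(\xi)^{-1}p$. Testing with a radial Gaussian shows that $2\pi v$ is the mean of $\mathsf A(\theta)^{-1}p$ over the unit circle of $\tau^\perp$. Since $H_\tau=\frac12p\cdot v$,
$$H_\tau(y,p)=\frac1{8\pi^2}\int_S\mathsf A(\theta)^{-1}p\cdot p\,d\theta.$$

Let $c=y\cdot\tau\in(0,1)$, and let $p$ point along the meridian through $y$ and $\tau$. Put
$$b_i^2=c^2+(1-c^2)K_3/K_i,\qquad i=1,2.$$
For a suitable angle $t$, the tangential part of $\theta$ has components $\cos t$ along the parallel and $c\sin t$ along the meridian. This vector and its perpendicular are eigenvectors of $\mathsf A(\theta)$, with eigenvalues $K_i(\cos^2t+b_i^2\sin^2t)$. Substituting $z=\tan t$ gives $H_\tau=h(c)|p|^2/4\pi$, where
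$$h(c)=\frac1\pi\int_{\mathbb R}\Big(\frac{c^2z^2}{K_1(1+b_1^2z^2)}+\frac1{K_2(1+b_2^2z^2)}\Big)\frac{dz}{1+c^2z^2}=\frac{b_2-c^2/b_1}{K_3(1-c^2)}.$$

Suppose $h$ were constant. Continue this identity analytically in $c^2$ through the upper half plane. If $K_1\ne K_3$, then $c^2/b_1$ is unbounded near the zero of $b_1^2$, while the other terms stay bounded. So $K_1=K_3$ and $b_1=1$. Then both $b_2$ and $b_2^2$ are affine in $c^2$, which forces $K_2=K_3$. Thus $h$ is not constant.

Rotations about $\tau$ preserve $H_\tau$, so a meridional momentum stays meridional along a geodesic. The latitude changes, while $h(c)|P|^2$ is conserved. Hence there is a short geodesic $(\bar Y,\bar P)$ on $[-T,0]$ with $|\bar P(-T)|<|\bar P(0)|$.

Put $Y=\bar Y\circ\lambda$, where $\lambda(0)=0$ and $\lambda'$ increases from $0$ to $1$ while $\lambda$ is close to $-T$. Then $\mathcal G=\lambda''\bar P(\lambda)$, so $\int|\mathcal G|<|P(0)|$. This proves the lemma for one pair $(y,p)$.

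Simultaneous rotations of $y,p,\tau$ preserve $H_\tau$, and they act transitively on unit covectors. Rescaling $\sigma$ adjusts $|p|$. This gives all other pairs. ∎

### 6.2 Realizing paths by necks

**Lemma 6.3.** *Let $u\in C^\infty(\overline{\mathcal U},\mathbb S^2)$ map a ball $\mathcal O\subset\mathcal U$ into a stereographic chart, and fix $\tau$. Let $Y(x,\sigma)$ be a smooth family of paths in that chart. Assume $Y(\cdot,0)=u$, and that $Y_\sigma$ has compact support in $\mathcal O\times(-\infty,0]$. Then there are smooth maps $u_\delta$, equal to $u$ outside a compact subset of $\mathcal O$, such that $u_\delta\to u$ in $L^1$ as $\delta\to0$, and*
$$\begin{aligned}\limsup[\mathcal R(u_\delta)]&\le\Big[\,|\mathcal R(u)-P(\cdot,0)|+\int|\mathcal G|\,d\sigma\Big],\\\limsup[\,|Du_\delta-Du|^2]&\le C(K_i)\Big[\int|Y_\sigma|^2\,d\sigma\Big].\end{aligned}$$
*On a lattice of lines of spacing $\delta$, we have $u_\delta=Y(\cdot,-\infty)$. The same holds for finitely many disjoint balls, each with its own $\tau$ and chart.*

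**Proof.** Take $\tau=e_3$, and let $Y_\sigma=0$ for $\sigma\le-T$. In this proof, $O(\cdot)$ may depend on $Y$. Put $X=(x_1,x_2)/\delta$. Let $(r,\theta)$ be polar coordinates about the nearest line of $\delta\mathbb Z^2\times\mathbb R$. Let $\chi(X)$ be a periodic cutoff, equal to $1$ for $r\le\delta/8$ and to $0$ for $r\ge\delta/4$.

*The outer corrector.* Let $\mathcal L_y$ be the frozen planar operator, and let $U=v\log(r/\delta)+\varphi(\theta)$ belong to $(y,p)$. On the unit torus, $\mathcal L_y(\chi U)$ is $p\delta_0$ plus a smooth function of mean $-p$. So there is a smooth periodic $Z(y,p;X)$, vanishing on $\mathbb Z^2$, with
$$\mathcal L_y(\chi U+Z)=p\,\delta_0-p.$$
It is smooth in $y$ and linear in $p$.

*The ansatz.* With $\sigma=\delta^2\chi\log(r/\delta)$ and $f=P(\cdot,0)$, set
$$u_\delta=Y(x,\sigma)+\delta^2\chi\,\varphi(Y,P;\theta)+\delta^4\chi\,\varphi_2(x,\sigma,\theta)+\delta^2Z(u,f;X).$$

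To define $\varphi_2$, freeze $x$ and let $\chi=1$. Apply the cylinder operator
$$\partial_t(F_\xi\theta)+\partial_\theta(F_\xi\theta^\perp)-F_y$$
to the first three terms, using $\partial_t=\delta^2\partial_\sigma$. The coefficient of $\delta^2$ vanishes by (4.7). The coefficient of $\delta^4$ is
$$\partial_\sigma\big(F_\xi(Y,\Xi)\theta\big)-F_y(Y,\Xi)+\partial_\theta\big(\mathsf A(\theta^\perp)\partial_\theta\varphi_2+\text{terms independent of }\varphi_2\big).$$
Its integral over the circle is $\mathcal G$. Since $\mathsf A>0$, there is a unique periodic $\varphi_2$ of mean zero that makes it equal to $\mathcal G/2\pi$.

The correctors $\varphi$ and $\varphi_2$ vanish off the support of $Y_\sigma$. So $u_\delta$ is smooth across the lines, and it has the stated values there and outside $\mathcal O$.

*The errors.* We claim that
$$\mathcal R(u_\delta)=\mathcal R(u)-f+\frac{\delta^4}{2\pi r^2}\big(\mathcal G+O(\delta^2)\big)1_{\{\sigma\ge-T\}}+O(\delta^2/r).\tag{6.1}$$
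For $r\ge\delta/8$, the map $u_\delta$ equals $u+\delta^2(\chi U+Z)$ up to $\delta^4$ times a smooth function of $(x,X,\delta)$. This gives (6.1) there.

For $r<\delta/8$, the terms in which both derivatives fall on $(\sigma,\theta)$ were computed above. Including $\delta^2Z=O(\delta r)$ in their coefficients changes them by $O(\delta^3/r)$. Terms with exactly one such derivative are $O(\delta^2/r)$. The remaining terms equal $\mathcal R(u)+\mathcal L_uZ+O(\delta+|\sigma|)$. Here $\mathcal L_uZ=-f$ and $\delta+|\sigma|=O(\delta^2/r)$. This proves (6.1). Similarly,
$$|Du_\delta-Du|^2\le\frac{2\delta^4}{r^2}\big(|\Xi|^2+O(\delta^2)\big)1_{\{\sigma\ge-T\}}+O(\delta^2/r),\qquad\int_S|\Xi|^2\le C(K_i)|Y_\sigma|^2.$$

*The limit.* We have $[\delta^2/r]\to0$. Let $G(x,\sigma)\ge0$ be continuous and vanish for $\sigma\le-T$. Near a line, $d\sigma=\delta^2dr/r$, so
$$\frac{\delta^4}{2\pi r^2}G\,dx\rightharpoonup\Big(\int G\,d\sigma\Big)dx.$$
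The limit is absolutely continuous, so the convergence is uniform on balls. This handles all radii $\varrho\ge\varrho_0$. For $\varrho\le\varrho_0$, each term above contributes $O(\varrho_0^2+\delta)$ to $\varrho^{-1}\int_{B_\varrho}$, because each line carries mass $O(\delta^2)$ per unit length. Let $\delta\to0$ and then $\varrho_0\to0$. ∎

### 6.3 Proof of Theorem 6.1

Fix $\kappa<\kappa_1<1$. Suppose $u$ is smooth and $[\mathcal R(u)]<\epsilon'$.

At a point $x_0$ with $\mathcal R(u)(x_0)\ne0$, take $\tau$ and $Y_0$ from Lemma 6.2 for the pair $(u,\mathcal R(u))(x_0)$. On a small ball about $x_0$, use the stereographic chart centred at $u(x_0)$ and put
$$Y(x,\sigma)=u(x)+\zeta(x)\big(Y_0(\sigma)-u(x_0)\big),$$
where $\zeta$ is a cutoff. If the ball is small enough, then where $\zeta=1$ we have
$$|\mathcal R(u)-P(\cdot,0)|+\int|\mathcal G|\le\kappa_1|\mathcal R(u)|,\qquad\int|Y_\sigma|^2\le2C|\mathcal R(u)|.$$
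Elsewhere the left sides are bounded independently of $\zeta$.

By Vitali's theorem, we can choose finitely many disjoint balls and cutoffs so that the sets $\{\zeta=1\}$ cover $\{\mathcal R(u)\ne0\}$ up to a set $\Sigma$ of arbitrarily small measure. The balls are fixed before the cutoffs, so the bound on the left sides stays fixed as the cutoffs are sharpened. We have $[1_\Sigma]\le C|\Sigma|^{2/3}$. Lemma 6.3 therefore gives a smooth $u'$ with the same boundary values and
$$[\mathcal R(u')]<\kappa_1\epsilon',\qquad[\,|Du'-Du|^2]\le C\epsilon'.\tag{6.2}$$
It is as close to $u$ in $L^1$ as we wish.

We can also arrange that $u'$ oscillates by more than $l/2$ on a prescribed ball $\mathcal O$. If $\mathcal R(u)\equiv0$ there, first perturb $u$ slightly in $C^2$ so that this fails. Ellipticity makes this possible, and $[\mathcal R(u)]<\epsilon'$ persists. Then include a small ball inside $\mathcal O$ in the covering. On it, $u'$ is close to $Y_0(-\infty)$ on the lines and close to $u$ away from them.

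Now start from $u_0$, and let $(\mathcal O_j)$ be a countable base of balls. In step $j$, use $\epsilon'=\kappa_1^j\epsilon_0$ and the ball $\mathcal O_j$. By (6.2), the maps $u_j$ converge strongly in $W^{1,2}$ to a map $u$ with $[\,|Du-Du_0|^2]\le C\epsilon_0$. Since $\mathcal R(u_j)\to0$ in $L^1$, the limit is a weak critical point.

After step $j$, there are two balls in $\mathcal O_j$ on which the means differ by more than $l/2$. Choose all later changes so small in $L^1$ that this difference stays above $l/3$. Then $u$ has essential oscillation at least $l/3$ on every ball. ∎

## 7 Conclusion and open problems

In the critical dimension, up to $n=8$, regularity needs only dilation invariance and strong convexity. In particular, the uni-constant assumption is unnecessary for Cosserat shells. For the three-dimensional Oseen–Frank equations, that assumption is exactly what the small Morrey norm theorem requires.

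We do not know whether Theorem 5.1 holds for $n\ge9$. Our argument needs the left side of (5.20) to stay below $1/2$, and this fails there. The solutions in Theorem 6.1 are not claimed to be stationary. It would be interesting to know whether stationarity restores partial regularity for nearly equal Frank constants. We have not treated boundary regularity or a vanishing Cosserat couple modulus.
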